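\documentclass[11pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def \F {\mathbb{F}}
\def \Q {\mathbb{Q}}
\def \Z {\mathbb{Z}}
\def \tr {\operatorname{tr}}
\def \Frob {\operatorname{Frob}}

\numberwithin{equation}{section}

\title[Short character sums over $\F_q[T]$]{On short character sums and the M\"{o}bius function over $\F_q[T]$ for every odd $q$}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $q$ be any odd prime power, and let $\eta>0$. We show that for all squarefree $D \in \F_q[T]$ outside a set of power-saving size, the quadratic character mod $D$ has power-saving cancellation on every interval of length $|D|^\eta$. For almost all primes $P$, every interval of length polylogarithmic in $|P|$ contains both a residue and a non-residue. The proof combines the method of Burgess with the Riemann Hypothesis for hyperelliptic curves over $\F_q(T)$, chosen to have no constant part. We deduce that the M\"{o}bius function cancels in arbitrarily short intervals around any $p$-th power, where $p$ is the characteristic, and around any $T^n$. We also give a conditional analog over the integers.
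\end{abstract}

\maketitle

\section{Introduction}

The work \cite{SS22} of Sawin and Shusterman on the Chowla and twin primes conjectures over $\F_q[T]$ rests on a bound for very short character sums, and that bound requires $q$ to be large. Here we prove a substitute which holds for every odd $q$, at the cost of a small set of exceptional moduli.

Throughout, $q$ is a power of an odd prime $p$, and $|f| = q^{\deg(f)}$. A prime of $\F_q[T]$ is a monic irreducible polynomial. For a squarefree monic $D$, the Jacobi symbol
\begin{equation}
\chi_D(f) = \left( \frac{f}{D} \right)
\end{equation}
is the primitive real character mod $D$.

\subsection{The main result - short character sums}

One expects the sum of $\chi_D$ over an interval of length $|D|^\eta$ to have cancellation for each $\eta>0$, wherever the interval is located. We prove this for almost all $D$.

\begin{thm} \label{MainRes}
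Fix an odd prime power $q$, and real numbers $0< \eta \leq 1/2$ and $\epsilon>0$. Then there exists $\sigma>0$ with the following property. For $Y$ a power of $q$, all but $O(Y^{1-2\eta+\epsilon})$ of the squarefree monic $D$ with $|D| = Y$ satisfy
\begin{equation}
\max_{f \in \F_q[T]} \left| \sum_{|h|<H} \chi_D(f+h) \right| \leq H Y^{-\sigma}
\end{equation}
for every power $H$ of $q$ with $H \geq Y^{\eta}$.
\end{thm}

For $\eta>1/4$ no exceptions are needed, by the method of Burgess \cite{Bur57}, whose function field version is in \cite{Hsu99}. By \cite[Theorem 1.4, Corollary 2.6]{SS22} the same is true for any $\eta$ once $q>e^2/\eta^2$. That result was extended to a wide class of trace functions in \cite{SS25}. These geometric bounds involve Betti numbers that grow exponentially, so for a given field they are trivial when $\eta$ is small.

Over the integers, character sums below the Burgess range have been studied on average over the modulus by Konyagin and Shparlinski \cite{KS15}, and by Munsch, Shparlinski, Sun, and Xiao \cite{MSSX26}. In these works the interval is the same for all the moduli. The point of Theorem \ref{MainRes} is that the maximum over $f$ is taken after $D$ is chosen. This is what our application to the M\"{o}bius function requires.

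For prime moduli we can treat far shorter intervals.

\begin{thm} \label{PrimeRes}
Fix an odd prime power $q$, and let $P$ range over the primes of degree $m$.
\begin{enumerate}
\item For an integer $t$ with $\sqrt m \leq t \leq m/2$, all but a proportion $O(q^{-t})$ of the primes $P$ satisfy
\begin{equation}
\max_{f \in \F_q[T]} \left| \sum_{\deg(h)<t} \chi_P(f+h) \right| \leq 2^{-\frac{t^2}{40m}} q^t.
\end{equation}
\item For all but a proportion $O(m^{-2})$ of the primes $P$, and for every $f \in \F_q[T]$, the set
\begin{equation}
\left\{ f+h : \deg(h) < 2 \log_2 m \right\}
\end{equation}
contains both a nonzero square and a nonsquare mod $P$.
\end{enumerate}
The implied constants depend only on $q$.
\end{thm}

The number of free coefficients in (2) is optimal up to a factor depending on $q$. Indeed, Weil's bound shows that every $P$ has an interval of squares with $\log_q m - O(1)$ free coefficients.

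\subsection{An application - M\"{o}bius in very short intervals}

The Riemann Hypothesis gives cancellation for the M\"{o}bius function $\mu$ among the polynomials of degree $n$ in an interval, or in a progression, that has somewhat more than $q^{n/2}$ elements. For some special intervals and progressions, we show that it is enough for the number of elements to tend to infinity, however slowly. We extend $\mu$ to nonzero polynomials by $\mu(cf) = \mu(f)$ for $c \in \F_q^\times$, and write $\mathcal M_d$ for the set of monic polynomials of degree $d$.

\begin{thm} \label{MobRes}
Fix a power $q$ of an odd prime $p$, and a prime $P \in \F_q[T]$. Then for every integer $d \geq 1$, each of the sums
\begin{align}
&\sum_{g \in \mathcal M_d} \mu(a^p+g), && a \in \F_q[T], \ \deg(a^p)>d, \label{Mob1} \\
&\sum_{g \in \mathcal M_d} \mu(c+gP^n), && c \in \F_q^\times, \ n \geq 1, \label{Mob2} \\
&\sum_{\deg(g)<d} \mu(T^n+g), && n \geq d, \label{Mob3}
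\end{align}
is $O \left( 2^{-d/(90p^2)} q^d \right)$, with the implied constant depending only on $q$ and $P$.
\end{thm}

Cancellation in \eqref{Mob2} for $p=3$ and $c=1$ is \cite[Theorem 1.12]{SS22}. The proof there uses the fact, closely related to the work of Conrad, Conrad, and Gross \cite{CCG08}, that $\mu$ agrees with a quadratic character on the polynomials with a given derivative. This leads to character sums of length about $|D|^{1/p}$, which lie in the Burgess range only for $p=3$. The geometric bound of \cite{SS22} covers them if $q>e^2p^2$. We use the same reduction, and Theorem \ref{MainRes} lets us include the remaining fields, among them all prime fields $\F_p$ with $p \geq 5$.

For intervals with an arbitrary center, Sawin \cite{Saw21} goes below the square root when $p$ and $q$ are large and a positive proportion of the coefficients are free. Theorem \ref{MobRes} requires no such proportion.

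\subsection{The key ingredient - curves with no constant part}

The argument of Burgess turns one interval of length $H$ without cancellation into almost $H^2$ residues $w$ mod $D$ for which the much shorter sum
\begin{equation} \label{TinySum}
\sum_{b \in B} \chi_D(w+b)
\end{equation}
is large. As in the work of Davenport and Erd\H{o}s \cite{DE52}, Weil's bound for the moments of \eqref{TinySum} shows that there are at most about $|D|^{1/2}$ such residues. Comparing the two counts gives the exponent $1/4$.

The complete sums in these moments are multiplicative in $D$. At primes they are essentially the Frobenius traces of the curves
\begin{equation} \label{IntroCurve}
y^2 = (x+b_1) \cdots (x+b_{2k})
\end{equation}
over $\F_q(T)$, and these curves do not depend on $D$. Square root cancellation in the sum over $D$ would therefore lower the average number of such residues from $|D|^{1/2}$ to $|D|^\epsilon$.

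Deligne's theorem gives this cancellation unless the cohomology of \eqref{IntroCurve} has a geometrically constant part. Such a part does occur, for instance if the $b_i$ are distinct constants. However, the set $B$ does not have to be an interval, and we take it to consist of polynomials with coefficients in $\{0,1\}$. Every curve \eqref{IntroCurve} then degenerates at $T=0$ to a union of rational curves, and a constant part is excluded by its weight.

\subsection{A conditional result over the integers}

Burgess showed in \cite{Bur63} that a run of consecutive quadratic residues, or of non-residues, modulo a prime number $p$ has length $O(p^{1/4} \log p)$. As is pointed out in \cite{MSSX26}, the Riemann Hypothesis for Dirichlet $L$-functions does not seem to help with intervals away from the origin. For almost all $p$, the Riemann Hypothesis for curves over $\Q$ does help.

\begin{thm} \label{IntRes}
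Assume that for every finite set $O \subseteq \Z$ of even size at least $4$, the completed $L$-function of the Jacobian of $y^2 = \prod_{b \in O}(x+b)$ is entire of order $1$, satisfies the expected functional equation, and has all of its zeros on the critical line. Fix $\epsilon>0$. Then for a set of prime numbers $p$ of relative density $1$, any $(\log p)^{2+\epsilon}$ consecutive integers include both a quadratic residue and a quadratic non-residue mod $p$.
\end{thm}

\subsection{Further directions}

Our results fall short of removing the hypothesis on $q$ from the twin prime theorem of \cite{SS22}, or from its extension to large prime fields by Gou, Wang, and Xu \cite{GWX26}. The moduli that arise in that problem form a set so sparse that all of them could be exceptional in Theorem \ref{MainRes}. We leave open the following problems.
\begin{itemize}
\item Removing the exceptional set from Theorem \ref{MainRes}.
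\item Treating characters of higher order. The components of our degenerate fiber then need not be rational.
\end{itemize}

\subsection{Notation}

We write $d(f)$ for the degree of $f$, with $d(0) = -\infty$, and $\mathcal H_m$ for the set of squarefree polynomials in $\mathcal M_m$. We put
\begin{equation}
\lambda = \log_2 q, \quad V_t = \{h \in \F_q[T] : d(h)<t\}, \quad B_r = \left\{ \sum_{i=0}^{r-1} e_iT^i : e_i \in \{0,1\} \right\}.
\end{equation}
For a squarefree monic $D$ we set
\begin{equation}
S(D,t) = q^{-t} \max_{f \in \F_q[T]} \left| \sum_{h \in V_t} \chi_D(f+h) \right|.
\end{equation}
Since $V_{t+1}$ is a union of cosets of $V_t$, the quantity $S(D,t)$ is nonincreasing in $t$. Implied constants may always depend on $q$. The numbering in our references to \cite{SS22} is that of the arXiv version.

\section{Complete sums}

For a nonempty set $O \subseteq B_r$ of even size, we put
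\begin{equation}
F_O(x) = \prod_{b \in O} (x+b).
\end{equation}
Let $\Delta_O \in \F_q[T]$ be the product of the differences $b-b'$ over the unordered pairs of distinct elements of $O$, which is defined up to sign. Let $n_O$ be the number of distinct roots of $\Delta_O$ in $\overline{\F_q}$. This section is devoted to the following estimate.

\begin{prop} \label{CompleteProp}
For every integer $j \geq 1$ we have
\begin{equation}
\left| \sum_{\substack{d(P) = j \\ P \nmid \Delta_O}} \ \sum_{w \bmod P} \chi_P(F_O(w)) \right| \leq \#O \cdot (n_O+1) \frac{q^j}{j}.
\end{equation}
\end{prop}

If $\#O=2$, every inner sum equals $-1$ and the bound is clear. We therefore assume that $\#O = 2g+2$ with $g \geq 1$.

Let $K = \F_q(T)$, let $C$ be the smooth projective curve of genus $g$ over $K$ with affine equation $y^2 = F_O(x)$, and let $J$ be its Jacobian. The curve $C$ extends to a smooth proper family $\pi \colon \mathcal C \to U$ over
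\begin{equation}
U = \operatorname{Spec} \F_q \left[ T, \Delta_O^{-1} \right].
\end{equation}
For a prime number $\ell \neq p$, the sheaf $\mathcal F = R^1 \pi_* \Q_\ell$ is lisse of rank $2g$, pure of weight $1$, and self-dual up to a Tate twist.

Since $F_O$ is monic of even degree, each fiber has two rational points at infinity. So if $P \nmid \Delta_O$ is a prime of degree $j$ with a root $\theta \in U(\F_{q^j})$, counting points on the fiber over $\theta$ gives
\begin{equation} \label{TraceEq}
\sum_{w \bmod P} \chi_P(F_O(w)) = -1 - \tr \left( \Frob_{q^j}, \mathcal F_\theta \right).
\end{equation}

\begin{lem} \label{TameLem}
The sheaf $\mathcal F$ is tamely ramified at every point of $\mathbb P^1 \setminus U$.
\end{lem}

\begin{proof}
The branch points of $C$ are $K$-rational, so $J[2]$ is $K$-rational, and the Galois group of $K(J[4])/K$ is a $2$-group. By Raynaud's criterion \cite[IX, Proposition 4.7]{SGA7}, an abelian variety whose $4$-torsion is rational has semistable reduction at all places of odd residue characteristic. Hence the inertia groups of $K(J[4])$ act unipotently on $H^1(C_{\overline K}, \Q_\ell)$.

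A wild inertia group of $K$ is a pro-$p$ group with $p$ odd. It therefore fixes $K(J[4])$, and acts unipotently. Its image is also finite because $\ell \neq p$, so it acts trivially.
\end{proof}

The next lemma is where the choice of $B_r$ is used. The description of the special fiber in its proof is a case of the general description of the reduction of a hyperelliptic curve through clusters of branch points, for which see \cite{DDMM23}. We include a direct argument.

\begin{lem} \label{NoConstLem}
The geometric fundamental group of $U$ has no nonzero invariants on the generic stalk of $\mathcal F$.
\end{lem}

\begin{proof}
Let $\Omega$ be an algebraic closure of $\F_q((T))$, with its valuation $v$ normalized by $v(T)=1$. Choose a finite extension $K_1 \subseteq \Omega$ of $\F_q((T))$ over which $C$ has a semistable model. We claim that each irreducible component $Z$ of the geometric special fiber is a rational curve.

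The component $Z$ defines an extension of $v$ to $\Omega(C)$ with the same value group, and with residue field $\overline{\F_q}(Z)$. As $\Omega(C)$ is finite over $\Omega(x)$, some element of $\Omega(x)$ has a residue that is transcendental over $\overline{\F_q}$. Factoring that element into linear terms, we find
\begin{equation}
z = \frac{x-c}{e}, \qquad c \in \Omega, \ e \in \Omega^\times,
\end{equation}
of valuation $0$ whose residue $\overline z$ is transcendental. Our valuation thus restricts on $\Omega(x)$ to the Gauss valuation in $z$, whose residue field is $\overline{\F_q}(\overline z)$.

Write $F_O(x) = \gamma F_1(z)$, where $\gamma \in \Omega^\times$ and $F_1$ has integral coefficients and nonzero reduction $\overline{F_1}$. The roots of $\overline{F_1}$ are the reductions of those elements $(-b-c)/e$, with $b \in O$, that are integral. If $\overline{F_1}$ had three distinct roots, there would be $b_1,b_2,b_3 \in O$ with
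\begin{equation}
v(b_1-b_2) = v(b_1-b_3) = v(b_2-b_3) = v(e).
\end{equation}
The coefficients of $T^{v(e)}$ in $b_1,b_2,b_3$ would then be pairwise distinct, which is impossible as they lie in $\{0,1\}$. So $\overline{F_1}$ has at most two distinct roots.

The field $\Omega(C)$ is obtained from $\Omega(x)$ by adjoining a square root of $F_1$. If $\overline{F_1}$ is a square, the Gauss valuation splits in this extension because $p$ is odd, and $\overline{\F_q}(Z) = \overline{\F_q}(\overline z)$. Otherwise, $\overline{\F_q}(Z)$ is obtained from $\overline{\F_q}(\overline z)$ by adjoining a square root of $\overline{F_1}$, so it is the function field of a conic. This proves the claim.

It follows that $J$ has toric reduction over $K_1$, see \cite[Chapter 9]{BLR90}. By \cite[IX]{SGA7}, the invariants of the inertia group of $K_1$ on $H^1(C_\Omega, \Q_\ell)$ are then the first cohomology of the dual graph of the special fiber. Frobenius acts on this space with finite order.

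Now let $W$ be the space of invariants of the geometric fundamental group of $U$. The absolute Galois group of $K$ acts on $W$ through that of $\F_q$. Since $\mathcal F$ is pure of weight $1$, the eigenvalues of $\Frob_q$ on $W$ have absolute value $q^{1/2}$. On the other hand, $W$ is fixed by the inertia group of $K_1$, so a positive power of $\Frob_q$ acts trivially on $W$. Hence $W=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CompleteProp}]
The group $H^0_c(U_{\overline{\F_q}}, \mathcal F)$ vanishes because $U$ is an affine curve and $\mathcal F$ is lisse. The group $H^2_c(U_{\overline{\F_q}}, \mathcal F)$ vanishes by Lemma \ref{NoConstLem} and duality. By Lemma \ref{TameLem} and the Grothendieck--Ogg--Shafarevich formula, we get
\begin{equation}
\dim H^1_c \left( U_{\overline{\F_q}}, \mathcal F \right) = 2g(n_O-1).
\end{equation}
This group has weights at most $2$ by \cite[Th\'{e}or\`{e}me 3.3.1]{Del80}, so the trace formula gives
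\begin{equation}
\left| \sum_{\theta \in U(\F_{q^j})} \tr \left( \Frob_{q^j}, \mathcal F_\theta \right) \right| \leq 2g(n_O-1)q^j.
\end{equation}
At most $2q^{j/2}$ of the points $\theta$ have degree less than $j$ over $\F_q$, and each of them contributes at most $2gq^{j/2}$ in absolute value. The other points are the roots of the primes $P \nmid \Delta_O$ of degree $j$, each such prime having $j$ roots. By \eqref{TraceEq}, the sum in the proposition is therefore at most
\begin{equation}
\left( 2g(n_O+1)+1 \right) \frac{q^j}{j}
\end{equation}
in absolute value, which suffices.
\end{proof}

\section{Moments}

For a squarefree monic $D$, an integer $r \geq 1$, and $w \in \F_q[T]/(D)$, we set
\begin{equation}
\Phi_{D,r}(w) = 2^{-r} \sum_{b \in B_r} \chi_D(w+b).
\end{equation}

\begin{prop} \label{MomentProp}
Let $k$, $r$, $m$ be positive integers with $r \leq m$. Then
\begin{equation} \label{PrimeMoment}
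\sum_{d(P) = m} \ \sum_{w \bmod P} \Phi_{P,r}(w)^{2k} \leq \left( k^k 2^{-rk} q^m + 7k^3r \right) \frac{q^m}{m}.
\end{equation}
Moreover, for every $\epsilon>0$ we have
\begin{equation} \label{SquarefreeMoment}
\sum_{D \in \mathcal H_m} \ \sum_{w \bmod D} \Phi_{D,r}(w)^{2k} \ll 2^{-rk} q^{2m} + q^{(1+\epsilon)m}
\end{equation}
with the implied constant depending only on $q$, $k$, and $\epsilon$.
\end{prop}

For $\mathbf b = (b_1, \dots, b_{2k}) \in B_r^{2k}$ we put
\begin{equation}
A_{\mathbf b}(D) = \sum_{w \bmod D} \ \prod_{i=1}^{2k} \chi_D(w+b_i).
\end{equation}
This is a multiplicative function of the squarefree polynomial $D$, and it is bounded by $|D|$ in absolute value. We call $\mathbf b$ \emph{paired} if each element of $B_r$ occurs in it an even number of times.

Suppose that $\mathbf b$ is not paired, and let $O$ be the set of elements that occur an odd number of times. Then $O$ is nonempty of even size, and
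\begin{equation} \label{DiscBound}
n_O \leq d(\Delta_O) < 2k^2r.
\end{equation}
Each of the other elements of $\mathbf b$ only removes one residue from the sum over $w$ mod a prime $P$. Hence
\begin{equation} \label{RemoveEven}
\left| A_{\mathbf b}(P) - \sum_{w \bmod P} \chi_P(F_O(w)) \right| \leq k.
\end{equation}
In particular, Weil's bound gives
\begin{equation} \label{WeilEq}
|A_{\mathbf b}(P)| \leq 3k|P|^{1/2}, \qquad P \nmid \Delta_O.
\end{equation}

\begin{lem} \label{PrimeSumLem}
If $\mathbf b$ is not paired, then for every $j \geq 1$ we have
\begin{equation}
\left| \sum_{d(P)=j} A_{\mathbf b}(P) \right| \leq 7k^3r \frac{q^j}{j}.
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{CompleteProp}, \eqref{DiscBound}, and \eqref{RemoveEven}, the primes that do not divide $\Delta_O$ contribute at most $(4k^3r+k)q^j/j$. There are at most $2k^2r/j$ other primes of degree $j$, and each of them contributes at most $q^j$.
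\end{proof}

We pass from primes to squarefree moduli by the usual deduction of the Lindel\"{o}f bound from the Riemann Hypothesis.

\begin{lem} \label{SquarefreeSumLem}
If $\mathbf b$ is not paired and $r \leq m$, then for $0<\epsilon<1$ we have
\begin{equation}
\sum_{D \in \mathcal H_m} A_{\mathbf b}(D) \ll q^{(1+2\epsilon)m}
\end{equation}
with the implied constant depending only on $q$, $k$, and $\epsilon$.
\end{lem}

\begin{proof}
Our sum is the coefficient of $u^m$ in the polynomial
\begin{equation}
Z(u) = \prod_{d(P) \leq m} \left( 1 + A_{\mathbf b}(P) u^{d(P)} \right).
\end{equation}
Every complex number $z$ satisfies $|1+z| \leq \exp(\operatorname{Re} z + |z|^2/2)$. So on the circle $|u| = q^{-1-\epsilon}$ we have $|Z(u)| \leq \exp(\Sigma_1 + \Sigma_2)$, where
\begin{equation}
\Sigma_1 = \sum_{j=1}^m q^{-(1+\epsilon)j} \left| \sum_{d(P)=j} A_{\mathbf b}(P) \right|, \qquad
\Sigma_2 = \sum_{d(P) \leq m} \frac{A_{\mathbf b}(P)^2}{|P|^{2+2\epsilon}}.
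\end{equation}
The trivial bound and Lemma \ref{PrimeSumLem} give
\begin{equation}
\Sigma_1 \leq \sum_{j \geq 1} q^{-\epsilon j} \min \left\{ q^j, 7k^3r \right\} \leq \sum_{j \geq 1} q^{-\epsilon j/2} (7k^3r)^{1-\epsilon/2} \ll m^{1-\epsilon/2}.
\end{equation}
In $\Sigma_2$ we use \eqref{WeilEq} for $P \nmid \Delta_O$, and the trivial bound otherwise, to get
\begin{equation}
\Sigma_2 \leq 9k^2 \sum_P |P|^{-1-2\epsilon} + \sum_{j \geq 1} q^{-2\epsilon j} \min \left\{ q^j, 2k^2r \right\} \ll m^{1-\epsilon}.
\end{equation}
Thus $Z(u) \ll q^{\epsilon m}$ on our circle, and Cauchy's estimate completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{MomentProp}]
Expanding the power, we have
\begin{equation}
\sum_{w \bmod D} \Phi_{D,r}(w)^{2k} = 2^{-2rk} \sum_{\mathbf b \in B_r^{2k}} A_{\mathbf b}(D).
\end{equation}
The number of paired tuples is at most $1 \cdot 3 \cdots (2k-1) \cdot 2^{rk} \leq k^k 2^{rk}$, and for these we use the trivial bound. For the other tuples we sum over the modulus first, and apply Lemma \ref{PrimeSumLem} or Lemma \ref{SquarefreeSumLem}.
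\end{proof}

\section{Short sums}

\subsection{Amplification}

The two lemmas below are the argument of Burgess \cite{Bur57}, written for the set $B_r$. Let $D \in \mathcal H_m$, and let $r,s,t$ be positive integers with
\begin{equation} \label{Params}
t = r+s, \qquad s+t \leq m, \qquad q^s \geq 4m.
\end{equation}
Let $\mathcal A$ be the set of primes of degree $s$ that do not divide $D$. There are at least $q^s/(2s)$ primes of degree $s$, and at most $m/s$ of them divide $D$, so
\begin{equation} \label{SizeA}
\frac{q^s}{4s} \leq \# \mathcal A \leq q^s.
\end{equation}
Given $f \in \F_q[T]$, we define for each residue $w$ mod $D$ the multiplicity
\begin{equation}
\nu(w) = \# \left\{ (a,h) \in \mathcal A \times V_t : f+h \equiv aw \bmod D \right\}.
\end{equation}

\begin{lem} \label{EnergyLem}
We have
\begin{equation}
\sum_{w \bmod D} \nu(w) = \# \mathcal A \cdot q^t, \qquad \sum_{w \bmod D} \nu(w)^2 \leq 2 \# \mathcal A \cdot q^t.
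\end{equation}
In particular, the support of $\nu$ has at least $q^{s+t}/(8s)$ elements.
\end{lem}

\begin{proof}
The first equality is clear. The second sum counts the solutions of
\begin{equation}
a'h - ah' \equiv (a-a')f \bmod D, \qquad a,a' \in \mathcal A, \quad h,h' \in V_t.
\end{equation}
The left hand side has degree less than $s+t \leq m$, so as a polynomial it is determined by $a$ and $a'$. If $a=a'$, this forces $h=h'$, and there are $q^t$ solutions. If $a \neq a'$, it determines $h$ mod $a$, and $h$ determines $h'$, so there are at most $q^{t-s}$ solutions. The bound now follows from \eqref{SizeA}, and the last assertion follows from Cauchy's inequality.
\end{proof}

\begin{lem} \label{BurgessLem}
Under the conditions \eqref{Params}, for every integer $k \geq 1$ we have
\begin{equation}
S(D,t)^{2k} \leq \frac{8s}{q^{s+t}} \sum_{w \bmod D} \Phi_{D,r}(w)^{2k}.
\end{equation}
\end{lem}

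\begin{proof}
Take $f$ that attains the maximum in $S(D,t)$. For $a \in \mathcal A$ and $b \in B_r$ we have $ab \in V_t$, so translation by $ab$ preserves $V_t$. Averaging over $b$, and writing $\overline a$ for the inverse of $a$ mod $D$, we get
\begin{equation}
\sum_{h \in V_t} \chi_D(f+h) = \chi_D(a) \sum_{h \in V_t} \Phi_{D,r} \left( (f+h) \overline a \right).
\end{equation}
Taking absolute values and summing over $a$ gives
\begin{equation}
\# \mathcal A \cdot q^t S(D,t) \leq \sum_{w} \nu(w) \left| \Phi_{D,r}(w) \right|.
\end{equation}
By H\"{o}lder's inequality, the $2k$-th power of the right hand side is at most
\begin{equation}
\left( \sum_w \nu(w) \right)^{2k-2} \left( \sum_w \nu(w)^2 \right) \left( \sum_w \Phi_{D,r}(w)^{2k} \right),
\end{equation}
and we conclude with Lemma \ref{EnergyLem} and \eqref{SizeA}.
\end{proof}

\subsection{Squarefree moduli}

\begin{thm} \label{MaxMomentThm}
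Fix $0<\eta \leq 1/2$, an integer $k>\lambda/\eta$, and $\epsilon>0$. Then for nonnegative integers $m$ and $t$ with $t \geq \eta m$ we have
\begin{equation}
\sum_{D \in \mathcal H_m} S(D,t)^{2k} \ll q^{\left( 1 - 2\eta + \frac{\lambda}{k} + \epsilon \right) m}
\end{equation}
with the implied constant depending only on $q$, $\eta$, $k$, and $\epsilon$.
\end{thm}

\begin{proof}
We may assume that $m$ is large. As $S(D,t)$ is nonincreasing in $t$, it is enough to prove the bound with $t = \lfloor \eta m \rfloor$. Put
\begin{equation}
r = \left\lceil \frac{\lambda m}{k} \right\rceil, \qquad s = t-r.
\end{equation}
Since $\lambda/k<\eta \leq 1/2$, the conditions \eqref{Params} hold. We have $2^{rk} \geq q^m$, so Lemma \ref{BurgessLem} and \eqref{SquarefreeMoment} bound our sum by
\begin{equation}
\ll m q^{r-2t} q^{(1+\epsilon/2)m},
\end{equation}
which gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainRes}]
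Let $Y=q^m$ and $t = \lceil \eta m \rceil$. Choose an integer $k$ with $\lambda/k < \min\{\eta, \epsilon/3\}$, and put $\sigma = \epsilon/(6k)$. By Theorem \ref{MaxMomentThm} with $\epsilon/3$ in place of $\epsilon$, the number of $D \in \mathcal H_m$ with $S(D,t)>Y^{-\sigma}$ is $O(Y^{1-2\eta+\epsilon})$. For the other $D$, the bound extends to all longer intervals by monotonicity.
\end{proof}

\subsection{Prime moduli}

In both parts of Theorem \ref{PrimeRes} we may assume that $m$ is large in terms of $q$.

\begin{proof}[Proof of Theorem \ref{PrimeRes}(1)]
We take
\begin{equation}
r = \left\lfloor \frac{t}{2} \right\rfloor, \qquad s = t-r, \qquad k = \left\lceil \frac{2\lambda m}{r} \right\rceil.
\end{equation}
As $\sqrt m \leq t \leq m/2$, the conditions \eqref{Params} hold, and $k \leq 5\lambda m/t \leq 2^{r/2}$. Therefore $k^k2^{-rk} \leq 2^{-rk/2} \leq q^{-m}$. From Lemma \ref{BurgessLem} and \eqref{PrimeMoment} we obtain
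\begin{equation}
\sum_{d(P)=m} S(P,t)^{2k} \ll srk^3 q^{-3t/2} \frac{q^m}{m} \ll q^{-5t/4} \frac{q^m}{m}.
\end{equation}
So the proportion of primes with $S(P,t)>q^{-t/(8k)}$ is $O(q^{-t})$. Finally,
\begin{equation}
q^{-\frac{t}{8k}} \leq q^{-\frac{t^2}{40\lambda m}} = 2^{-\frac{t^2}{40m}},
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PrimeRes}(2)]
We take
\begin{equation}
t = \lceil 2\log_2 m \rceil, \qquad r = \lceil \log_2 (\lambda m) \rceil, \qquad s = t-r, \qquad R = 2^r.
\end{equation}
The set in the statement is $f+V_t$. Since $s = \log_2 m + O(1)$ and $q \geq 3$, the conditions \eqref{Params} hold. In place of a moment we use the nonnegative function
\begin{equation} \label{DefG}
\begin{split}
\Psi_P(w) &= \prod_{b \in B_r} \frac{1+\chi_P(w+b)}{2} + \prod_{b \in B_r} \frac{1-\chi_P(w+b)}{2} \\
&= 2^{1-R} \sum_{\substack{O \subseteq B_r \\ \#O \text{ even}}} \chi_P(F_O(w)),
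\end{split}
\end{equation}
where $F_\emptyset = 1$.

Let $O$ be nonempty. Each root of $\Delta_O$ is a root of a nonzero polynomial of degree less than $r$ with coefficients in $\{0, \pm 1\}$. Hence $n_O \leq r3^r$, and no prime of degree $m$ divides $\Delta_O$. As $2^{-R} \leq q^{-m}$, Proposition \ref{CompleteProp} gives
\begin{equation} \label{GSum}
\sum_{d(P)=m} \ \sum_{w \bmod P} \Psi_P(w) \leq \left( 2 + 2^r(r3^r+1) \right) \frac{q^m}{m} \ll r6^r \frac{q^m}{m}.
\end{equation}

Suppose that $\chi_P$ omits one of the values $\pm 1$ on $f+V_t$, and define $\nu$ using this $f$. If $w \equiv (f+h) \overline a$ is in the support of $\nu$, then
\begin{equation}
\chi_P(w+b) = \chi_P(a) \chi_P(f+h+ab), \qquad b \in B_r.
\end{equation}
At most one of these values is zero, and the others are all equal, so $\Psi_P(w) \geq 1/2$. By Lemma \ref{EnergyLem}, the prime $P$ contributes at least $q^{s+t}/(16s)$ to \eqref{GSum}. The proportion of such primes is thus
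\begin{equation}
\ll rs6^rq^{-s-t} \ll (\log m)^2 \left( \frac{6}{q^3} \right)^{\log_2 m} \ll m^{-2},
\end{equation}
because $q^3/6>4$.
\end{proof}

\section{The M\"{o}bius function}

We deduce Theorem \ref{MobRes} from a more general statement.

\begin{thm} \label{MobThm}
Fix a monic $N \in \F_q[T]$. Let $M$ be a monic polynomial all of whose prime factors divide $N$, let $a \in \F_q[T]$ be coprime to $M$, and let $d$ be a positive integer with $d(a^p) \neq d + d(M^p)$. Then for every $g_* \in \F_q[T]$ we have
\begin{equation} \label{MobThmEq}
\sum_{\substack{g \in \mathcal M_d \\ g \equiv g_* \bmod N}} \mu(a^p+gM^p) \ll 2^{-\frac{d}{90p^2}} q^d
\end{equation}
with the implied constant depending only on $q$ and $N$.
\end{thm}

In this section $t = \lceil d/p \rceil$. Two polynomials in $\mathcal M_d$ have the same derivative exactly when they differ by $s^p$ for some $s \in V_t$. This partitions $\mathcal M_d$ into $q^{d-t}$ classes of size $q^t$. The first lemma is a form of \cite[Lemma 3.2]{SS22}. For the properties of the Jacobi symbol we refer to \cite[Chapter 3]{Ros02}.

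\begin{lem} \label{PelletLem}
Let $a,M,d$ be as in Theorem \ref{MobThm}. Let $g \in \mathcal M_d$ have $g' \neq 0$, and let $G$ be the monic scalar multiple of $g'$. Put $f_s = a^p+(g+s^p)M^p$. Then
\begin{equation}
\mu(f_s) = \pm \left( \frac{f_s}{G} \right), \qquad s \in V_t,
\end{equation}
with a sign that does not depend on $s$.
\end{lem}

\begin{proof}
By our assumption on the degrees, the degree $n \geq 1$ and the leading coefficient $c$ of $f_s$ do not depend on $s$. Let $F = f_s/c$, and let $\psi$ be the quadratic character of $\F_q$. Pellet's formula says that
\begin{equation}
\mu(F) = (-1)^n \psi(\operatorname{Disc} F) = (-1)^n \psi(-1)^{\frac{n(n-1)}{2}} \left( \frac{F'}{F} \right).
\end{equation}
We have $F' = c^{-1}g'M^p$, which is a scalar multiple of $GM^p$ independent of $s$. Quadratic reciprocity now gives
\begin{equation}
\mu(f_s) = \pm \left( \frac{GM^p}{F} \right) = \pm \left( \frac{f_s}{G} \right) \left( \frac{f_s}{M} \right)^p.
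\end{equation}
Here the signs depend only on $n$, $c$, $d(M)$, and the degree and leading coefficient of $g'$. As $f_s \equiv a^p$ mod $M$, the last factor is nonzero and independent of $s$.
\end{proof}

For $g' \neq 0$, let $u(g)$ be the product of the primes whose squares divide $g'$.

\begin{lem} \label{SquareLem}
For $0 \leq z \leq d/p$ and $\epsilon>0$, the number of $g \in \mathcal M_d$ for which $g'=0$ or $d(u(g))>z$ is $O(q^{d-z+\epsilon d})$, with the implied constant depending only on $q$ and $\epsilon$.
\end{lem}

\begin{proof}
Write $g = \sum_{i=0}^{p-1} T^ig_i^p$. As $g$ ranges over $\mathcal M_d$, the $g_i$ range independently over cosets of spaces $V_{t_i}$ with $t_i \geq d/p-1$. We have
\begin{equation}
g' = g_1^p + \sum_{i=2}^{p-1} iT^{i-1}g_i^p, \qquad g'' = \sum_{i=2}^{p-1} i(i-1)T^{i-2}g_i^p.
\end{equation}
If $g''=0$ then $g_2=0$, which happens for a proportion $O(q^{-d/p})$ of all $g$. This accounts in particular for the case $g'=0$.

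Now fix the $g_i$ with $i \neq 1$ so that $g'' \neq 0$. The polynomial $u(g)$ divides $g''$, so by the divisor bound it takes $O(q^{\epsilon d})$ values as $g_1$ varies. For a squarefree $u$, the condition $u \mid g'$ determines $g_1^p$ mod $u$, and hence $g_1$ mod $u$. If $d(u)>z$, this leaves a proportion $O(q^{-z})$ of the choices of $g_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MobThm}]
We may assume that $d$ is large in terms of $q$ and $N$. Set
\begin{equation}
z = \frac{d}{8p}, \qquad \eta = \frac{3}{4p}, \qquad t_0 = \lceil \eta d \rceil, \qquad k = \lceil 8p\lambda \rceil, \qquad \epsilon = \frac{1}{40p}.
\end{equation}
By Lemma \ref{SquareLem}, the classes with $g'=0$ or $d(u(g))>z$ contribute $O(q^{d-d/(10p)})$ to \eqref{MobThmEq}, which is acceptable. Let $\mathcal R$ be a set of representatives for the remaining classes.

For $g \in \mathcal R$, let $G$ and $f_s$ be as in Lemma \ref{PelletLem}, and put $L = Nu(g)$. Let $D_g$ be the product of the primes that divide $G$ but do not divide $L$. Then $G = D_gE$, where every prime factor of $E$ divides $L$, and $D_g$ is squarefree and coprime to $LM$. Note that $t-d(L) \geq t_0$ for large $d$.

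Write $s = s_0+Lh$ with $d(s_0)<d(L)$ and $h \in V_{t-d(L)}$. The condition $g+s^p \equiv g_*$ mod $N$, and the Jacobi symbol of $f_s$ mod $E$, depend only on $s_0$. The $p$-th power map is a bijection mod $D_g$, so there is a $w$ with $(LMw)^p \equiv f_{s_0}$ mod $D_g$. Since $f_s = f_{s_0} + (LMh)^p$ and $p$ is odd, we get
\begin{equation}
\chi_{D_g}(f_s) = \chi_{D_g}(LM) \chi_{D_g}(w+h).
\end{equation}
We have no control over $w$, but the maximum in the definition of $S$ makes this irrelevant. By Lemma \ref{PelletLem}, the contribution of the class of $g$ to \eqref{MobThmEq} is at most
\begin{equation} \label{ClassBound}
q^t S \left( D_g, t-d(L) \right) \leq q^t S(D_g,t_0)
\end{equation}
in absolute value.

We next bound the number of $g \in \mathcal R$ with a given $D_g$. Such a $g$ is determined by $E$ and the leading coefficient of $g'$. There are $O(q^z)$ possibilities for $L$. For each of them, the number of monic $E$ of degree less than $d$ with all prime factors dividing $L$ is at most
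\begin{equation}
q^{\epsilon d/2} \prod_{P \mid L} \left( 1-|P|^{-\epsilon/2} \right)^{-1} \ll q^{\epsilon d/2} |L|^{\epsilon/2} \ll q^{\epsilon d}.
\end{equation}
Theorem \ref{MaxMomentThm}, with $\lambda/k \leq 1/(8p)$, therefore gives
\begin{equation}
\sum_{g \in \mathcal R} S(D_g,t_0)^{2k} \ll q^{z+\epsilon d} \sum_{m<d} \ \sum_{D \in \mathcal H_m} S(D,t_0)^{2k} \ll q^{\left( 1 - \frac{5}{4p} + 2\epsilon \right) d} \ll q^{d-t-\frac{d}{5p}}.
\end{equation}
As $\# \mathcal R \leq q^{d-t}$, H\"{o}lder's inequality bounds the sum of \eqref{ClassBound} over $\mathcal R$ by $O(q^{d-d/(10pk)})$. The theorem follows because $k \leq 9p\lambda$ and $q^{1/\lambda}=2$.
\end{proof}

\begin{remark}
The derivatives make up a proportion of about $q^{-d/p}$ of the polynomials of degree less than $d$, while the exceptional moduli for intervals of length $q^{d/p}$ make up a proportion of at most about $q^{-2d/p}$. So the proof uses the size of the exceptional set in Theorem \ref{MainRes}, and not only the fact that it has density zero.
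\end{remark}

\begin{proof}[Proof of Theorem \ref{MobRes}]
The bound for \eqref{Mob1} is the case $M=N=1$ of Theorem \ref{MobThm}.

For \eqref{Mob2}, write $c=a^p$ with $a \in \F_q^\times$, and $n = e+pn_1$ with $0 \leq e<p$. Then
\begin{equation}
c+gP^n = a^p + (gP^e)(P^{n_1})^p,
\end{equation}
and $gP^e$ ranges over the multiples of $P^e$ in $\mathcal M_{d+e \cdot d(P)}$. These form a union of residue classes mod $N=P^p$, and we apply Theorem \ref{MobThm} to each class.

For \eqref{Mob3} we may assume that $d \geq 3$. Let $f=T^n+g$. If $f(0) \neq 0$, then reversing the order of the coefficients of $f$ preserves $\mu(f)$. As $g$ ranges over the elements of $V_d$ with a given constant term $c \neq 0$, the reversed polynomial ranges over
\begin{equation}
c \left( c^{-1} + T^{n-d+1} g_1 \right), \qquad g_1 \in \mathcal M_{d-1}.
\end{equation}
So these terms are covered by \eqref{Mob2} with $P=T$. If $T$ divides $f$ exactly once, then $\mu(f) = -\mu(f/T)$, and the same argument applies with $n-1$ and $d-1$ in place of $n$ and $d$. The remaining terms vanish.
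\end{proof}

\begin{remark}
Some restriction on the prime factors of $M$ is needed in Theorem \ref{MobThm}. Suppose that $p \nmid d$, that $a=1$, and that $M$ is the product of all primes of degree less than $d$. Then the Jacobi symbol in Lemma \ref{PelletLem} always equals $1$, and $g'$ always has degree $d-1$ and leading coefficient $d$. The proof of that lemma shows that $\mu(1+gM^p)$ is then constant and nonzero on $\mathcal M_d$.
\end{remark}

\appendix

\section{Runs of residues over the integers}

We prove Theorem \ref{IntRes} by the method of Theorem \ref{PrimeRes}(2). Here $p$ is a varying prime number, and $\chi_p$ is the Legendre symbol. Let $X$ be large, and put
\begin{equation}
R = \lceil 2\log_2 X \rceil, \qquad H = 2 \left\lfloor (\log X)^{2+\epsilon/2} \right\rfloor.
\end{equation}
Call a prime $p \in (X/2,X]$ \emph{exceptional} if $\chi_p$ omits one of the values $\pm 1$ on some $H$ consecutive integers. It suffices to show that there are $o(X/\log X)$ exceptional primes.

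Let $O \subseteq \{1, \dots, R\}$ have size $2g+2 \geq 4$, put $F_O(x) = \prod_{b \in O}(x+b)$, and let $\mathcal N$ be the conductor of the Jacobian of $y^2=F_O(x)$. This Jacobian has good reduction at all $p>R$. At odd primes it is tamely ramified, by the proof of Lemma \ref{TameLem}, so its conductor exponent there is at most $2g$. At $2$ the exponent is $O(g \log (2g))$ by \cite[Theorem 6.2]{BK94}. Hence $\log \mathcal N \ll R^2$.

For $p>R$, the $p$-th coefficient of the $L$-function, in the analytic normalization, is
\begin{equation}
-p^{-1/2} \left( 1 + \sum_{w \bmod p} \chi_p(F_O(w)) \right).
\end{equation}
Under our hypothesis, \cite[Theorem 5.15]{IK04} bounds the sum up to $X$ of the coefficients of the logarithmic derivative of this $L$-function by
\begin{equation}
O \left( X^{1/2} (\log X) (g \log X + \log \mathcal N) \right)
\end{equation}
with an absolute implied constant. The proper prime powers and the primes $p \leq R$ contribute $O(gX^{1/2})$ to that sum. It follows that
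\begin{equation} \label{GRHSum}
\sum_{R<p \leq X} \frac{\log p}{p^{1/2}} \sum_{w \bmod p} \chi_p(F_O(w)) \ll X^{1/2} (\log X)^3.
\end{equation}
The same bound holds for $\#O=2$, as the inner sum is then $-1$.

Define $\Psi_p$ as in \eqref{DefG}, with $\{1, \dots, R\}$ in place of $B_r$. The term $O=\emptyset$ contributes $2^{1-R}p \leq 1$ to $\sum_w \Psi_p(w)$. Since $\Psi_p \geq 0$, we deduce from \eqref{GRHSum} that
\begin{equation} \label{IntGSum}
\sum_{X/2<p \leq X} \ \sum_{w \bmod p} \Psi_p(w) \ll X (\log X)^2.
\end{equation}

Suppose that $\chi_p$ omits one of the values $\pm 1$ on $f+1, \dots, f+H$. Let $\mathcal A$ be the set of prime numbers in $(H/(4R), H/(2R)]$. For $a \in \mathcal A$, $1 \leq h \leq H/2$, and $1 \leq b \leq R$ we have $h+ab \leq H$. As in the proof of Theorem \ref{PrimeRes}(2), this gives
\begin{equation}
\Psi_p \left( (f+h) \overline a \right) \geq 1/2.
\end{equation}
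If two pairs $(a,h)$ and $(a',h')$ give the same residue, then $a'h-ah' \equiv (a-a')f$ mod $p$. As $|a'h-ah'| \leq H^2<p/2$, this integer is determined by $a$ and $a'$. So there are $H/2$ solutions $(h,h')$ if $a=a'$, and at most $2R+1$ solutions otherwise. The total number of coincidences is thus $O(\# \mathcal A \cdot H)$. By Cauchy's inequality, the number of distinct residues $(f+h) \overline a$ is
\begin{equation}
\gg \# \mathcal A \cdot H \gg \frac{H^2}{R \log H}.
\end{equation}
Comparing this with \eqref{IntGSum}, we find that the number of exceptional primes is
\begin{equation}
\ll \frac{X (\log X)^3 \log H}{H^2} \ll \frac{X \log \log X}{(\log X)^{1+\epsilon}},
\end{equation}
which proves Theorem \ref{IntRes}.

\begin{thebibliography}{DDMM23}

\bibitem[BK94]{BK94} A. Brumer and K. Kramer, \emph{The conductor of an abelian variety}, Compositio Math. \textbf{92} (1994), 227--248.

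\bibitem[BLR90]{BLR90} S. Bosch, W. L\"{u}tkebohmert, and M. Raynaud, \emph{N\'{e}ron models}, Springer, 1990.

\bibitem[Bur57]{Bur57} D. A. Burgess, \emph{The distribution of quadratic residues and non-residues}, Mathematika \textbf{4} (1957), 106--112.

\bibitem[Bur63]{Bur63} D. A. Burgess, \emph{A note on the distribution of residues and non-residues}, J. London Math. Soc. \textbf{38} (1963), 253--256.

\bibitem[CCG08]{CCG08} B. Conrad, K. Conrad, and R. Gross, \emph{Prime specialization in genus $0$}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2867--2908.

\bibitem[DDMM23]{DDMM23} T. Dokchitser, V. Dokchitser, C. Maistret, and A. Morgan, \emph{Arithmetic of hyperelliptic curves over local fields}, Math. Ann. \textbf{385} (2023), 1213--1322.

\bibitem[DE52]{DE52} H. Davenport and P. Erd\H{o}s, \emph{The distribution of quadratic and higher residues}, Publ. Math. Debrecen \textbf{2} (1952), 252--265.

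\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'{E}S \textbf{52} (1980), 137--252.

\bibitem[GWX26]{GWX26} H. Gou, V. Y. Wang, and M. W. Xu, \emph{Landau's problems through ratios of $L$-functions}, arXiv:2611.18825.

\bibitem[Hsu99]{Hsu99} C.-N. Hsu, \emph{Estimates for coefficients of $L$-functions for function fields}, Finite Fields Appl. \textbf{5} (1999), 76--88.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[KS15]{KS15} S. V. Konyagin and I. E. Shparlinski, \emph{Quadratic non-residues in short intervals}, Proc. Amer. Math. Soc. \textbf{143} (2015), 4261--4269.

\bibitem[MSSX26]{MSSX26} M. Munsch, I. Shparlinski, Y.-C. Sun, and Y. Xiao, \emph{Square products, moments of quadratic character sums and random multiplicative functions over short intervals}, arXiv:2604.23661.

\bibitem[Ros02]{Ros02} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.

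\bibitem[Saw21]{Saw21} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. \textbf{170} (2021), 997--1026.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'{e}om\'{e}trie alg\'{e}brique (SGA 7 I)}, Lecture Notes in Math. \textbf{288}, Springer, 1972.

\bibitem[SS22]{SS22} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022), 457--506; arXiv:1808.04001.

\bibitem[SS25]{SS25} W. Sawin and M. Shusterman, \emph{Short sums of trace functions over function fields and their applications}, arXiv:2512.24080.

\end{thebibliography}

\end{document}
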